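\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand\R{\mathbb{R}}
\newcommand\M{\mathcal{M}}
\newcommand\G{\mathcal{G}}
\newcommand\Z{\mathcal{Z}}
\newcommand\K{\mathcal{K}}
\newcommand\bg{\mathbf{g}}
\newcommand\ve{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\grad}{grad}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}

\title[Instability of static solitons]{Instability of mirror-symmetric static solitons in Einstein--scalar systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
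We study whether gravity can stabilize a static lump of scalar fields. In flat space this is ruled out by Derrick's scaling argument, which has no direct counterpart on a curved space without spherical symmetry. We prove that every static, asymptotically flat, horizonless solution of the Einstein--scalar equations that is invariant under one reflection is unstable, unless the scalar field is constant. The linearized equations have an exponentially growing solution, and the ADM mass is not a local minimum. The number of fields, the target geometry, the potential and the strength of gravity are arbitrary. This settles the question for axisymmetric solitons. The proof replaces the dilation by a translation of one half of the soliton, corrected in a thin layer around the mirror. For solitons with no symmetry we show that the mass is not a local minimum under an explicit bound on the gravitational field.
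\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the stability of static solitons in general relativity coupled to scalar fields. Such solutions are localized, have no horizon and carry no conserved charge. They occur in models whose potential takes negative values, often as limits of black holes with scalar hair when the horizon shrinks to a point, see {\it e.g.} \cite{KKRS,NS}.

In Minkowski space, {\it Derrick's theorem} \cite{Derrick} says that no such soliton is stable. In three dimensions the gradient energy and the potential energy scale with the first and the third power of the size. Hence, the total energy of a static solution is a strict maximum along the family of its dilations.

Gravity obstructs this argument in two ways. A curved space has no dilations, and a perturbation is admissible only if it solves the Einstein constraints. In spherical symmetry one can integrate the constraint and rescale the areal radius, as in the work of Heusler and Straumann \cite{HS}, and numerical evidence for instability was given by Nucamendi and Salgado \cite{NS}. There are also non-existence theorems under sign conditions on the potential or on the energy density \cite{DG,HO,Hod}, and virial identities for axisymmetric fields \cite{HOPR}. Carloni and Rosa \cite{CR} proposed a covariant form of the scaling argument for irrotational spacetimes. It examines the action along a one-parameter rescaling and, as far as we can see, does not produce a solution of the constraints or a growing perturbation. Non-spherical static solitons were found numerically by Kleihaus, Kunz, Radu and Subagyo \cite{KKRS}. To our knowledge, it has remained open whether a non-spherical, strongly gravitating soliton can be stable.

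We consider the system
\begin{equation}\label{ES}
\Ric(\bg)=d\phi\otimes d\phi+V(\phi)\,\bg,\qquad \Box_{\bg}\phi=\grad V(\phi)
\end{equation}
for a Lorentzian metric $\bg$ in four dimensions and a map $\phi$ into a Riemannian manifold $Y$. Here $d\phi\otimes d\phi$ is the pull-back of the metric of $Y$, $\Box_\bg$ is the wave map operator, and $V:Y\to\R$ is an arbitrary smooth function. The case $Y=\R^k$ describes $k$ real scalar fields. For $\bg=-N^2dt^2+g$ on $\R\times M$ and time-independent $(g,N,\phi)$, system \eqref{ES} becomes
\begin{align}
\Ric&=N^{-1}\nabla^2N+d\phi\otimes d\phi+V(\phi)\,g,\label{s1}\\
\Delta N&=-V(\phi)\,N,\label{s2}\\
\dv(N\,d\phi)&=N\grad V(\phi),\label{s3}
\end{align}
where all operators refer to $g$.

Our main results, Theorems \ref{thm:growth} and \ref{thm:mass}, state that {\it a single reflection symmetry forces instability}. No further hypothesis on $V$, on $Y$ or on the size of the solution is made. We explain in Section \ref{sec:examples} that this covers axisymmetric solitons, including those of \cite{KKRS}. As a complement, Proposition \ref{prop:nosym} treats solitons without any symmetry in a range of moderate gravitational fields.

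The new step in the proof is the construction of a perturbation which solves the constraints and has negative energy. It rests on one observation: an infinitesimal translation across the mirror can be chosen so that the change of the metric and of the fields vanishes on the mirror. Its restriction to one half of space is then an admissible perturbation of zero energy. This perturbation has a corner, and the corner cannot vanish because the mass is not zero. Rounding it off lowers the energy.

Several ingredients come from earlier work. Restricting a zero mode to one side of its nodal set goes back to Courant, and reflections were used to study energy minimizers in flat space by Lopes \cite{Lopes}. To round off the corner we use concentrated test fields for which an elliptic correction becomes negligible. This is the device of singular Weyl sequences; see \cite{MKS} for its use in an instability proof for a coupled system. The energy is the canonical energy of Hollands and Wald \cite{HW}. The passage from negative energy to exponential growth follows Laval, Mercier and Pellat \cite{LMP} and, in general relativity, Prabhu and Wald \cite{PW}; we include a short proof in our setting. A Riemannian relative of our problem, the instability of Ricci-flat metrics with a Killing field, was recently treated by Ozuch \cite{Ozuch} with different test tensors.

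Section \ref{sec:results} contains the statements, and Section \ref{sec:examples} applies them to particular models. The growing solution is constructed in Section \ref{sec:instab}. All assertions about the mass are proved in Section \ref{sec:mass}.

\section{Results and comments}\label{sec:results}

We begin with the dynamical statement. Then we turn to the mass, and finally to solitons without symmetry.

\subsection{Instability of mirror-symmetric solitons}

Throughout, $(M,g)$ is a smooth, connected, complete three-manifold without boundary. The complement of a compact set in $M$, called the end, is identified with the exterior of a ball in $\R^3$. We put $r=|x|$ for large $|x|$ and extend $r$ to a smooth function $r\ge1$ on $M$. The notation $f=O_\infty(r^{-a})$ means that $|\partial^kf|\le C_kr^{-a-k}$ in the end for every $k\ge0$.

\begin{definition}\label{def:soliton}
A {\it soliton} is a smooth solution $(g,N,\phi)$ of \eqref{s1}--\eqref{s3} on $M$, with $N>0$ and $\phi$ non-constant, such that
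\begin{equation}\label{decay}
\begin{gathered}
g_{ij}=\Big(1+\frac{2m}r\Big)\delta_{ij}+O_\infty(r^{-1-\ve}),\qquad
N=1-\frac mr+O_\infty(r^{-1-\ve}),\\
\phi-\phi_\infty=O_\infty(r^{-1/2-\ve})
\end{gathered}
\end{equation}
for some $m\in\R$ and $\ve\in(0,1)$. The last condition refers to a chart of $Y$ around a point $\phi_\infty$.
\end{definition}

This is the usual fall-off of an isolated static system, {\it cf.} \cite{Beig}, and $m$ is the ADM mass. Both massive and massless fields are allowed. By \eqref{s2}, we have $V(\phi)=O_\infty(r^{-3-\ve})$.

\begin{definition}\label{def:mirror}
A soliton {\it has a mirror} if there is an isometric involution $\sigma$ of $(M,g)$ with the following properties:
\begin{enumerate}
\item $N\circ\sigma=N$ and $\phi\circ\sigma=\phi$;
\item $\sigma(x_1,x_2,x_3)=(x_1,x_2,-x_3)$ for large $r$;
\item the fixed set of $\sigma$ is a surface $\Sigma$ which divides $M$ into two open sets $M_\pm$ exchanged by $\sigma$.
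\end{enumerate}
\end{definition}

We write $H^s$ for the Sobolev spaces on $(M,g)$ and put $H^\infty=\bigcap_sH^s$. Consider a solution of system \eqref{ES} linearized at a soliton. Let $K$ and $\Pi$ be the first-order perturbations of the second fundamental form of the slice $\{t\}\times M$ and of the normal derivative of $\phi$. Its {\it kinetic energy} is
\begin{equation}\label{kinetic}
\K(t)=\int_MN\big(|K|^2-(\tr K)^2+|\Pi|^2\big)\,dv .
\end{equation}

\begin{theorem}[Exponential instability]\label{thm:growth}
Assume that a soliton has a mirror. Then system \eqref{ES}, linearized at this soliton, has a solution of class $C^\infty(\R;H^\infty)$ with time-symmetric Cauchy data such that
\[
\K(t)\ge c\,e^{\lambda t}\qquad\text{for all}\quad t\ge1,
\]
with constants $c,\lambda>0$. The function $\K$ does not change under gauge transformations generated by vector fields of class $C^\infty(\R;H^\infty)$.
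\end{theorem}

Thus $\|K(t)\|_{L^2}+\|\Pi(t)\|_{L^2}$ grows exponentially in each of these gauges, and the growth is not an effect of the coordinates.

The proof uses the following property of solitons, which needs no symmetry.

\begin{prop}\label{prop:m}
Every soliton satisfies $m\neq0$.
\end{prop}

\begin{rem}
The absence of a horizon is essential. The Schwarzschild solution has mirrors and is linearly stable, but each of its mirrors meets the horizon. We also emphasize that $\sigma$ has to fix $\phi$ itself. A reflection which must be compensated by a non-trivial isometry of $Y$ is not a mirror in our sense.
\end{rem}

\subsection{Solitons do not minimize the mass}

Derrick's theorem is a statement about the energy, and it has a nonlinear counterpart here. A pair $(g,\phi)$ gives time-symmetric Cauchy data for \eqref{ES} exactly when
\begin{equation}\label{constraint}
C(g,\phi):=|d\phi|^2+2V(\phi)-R(g)=0,
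\end{equation}
where $R(g)$ is the scalar curvature. Every soliton satisfies \eqref{constraint}, by \eqref{s2} and the trace of \eqref{s1}.

\begin{theorem}\label{thm:mass}
Assume that a soliton has a mirror. Then there is a smooth curve $(g_s,\phi_s)$ of asymptotically flat solutions of \eqref{constraint}, passing through $(g,\phi)$ at $s=0$, whose ADM masses satisfy
\[
m(g_s)=m-\kappa s^2+O(s^3)\qquad\text{with}\quad\kappa>0 .
\]
Outside a fixed compact set, $\phi_s=\phi$ and $g_s$ is conformal to $g$.
\end{theorem}

\subsection{Solitons without symmetry}

If the gravitational field is not too strong, the mirror can be dispensed with in the statement about the mass.

\begin{prop}\label{prop:nosym}
For every soliton there is a smooth curve of functions $w_s$, with $w_0=1$ and $w_s\to1+s$ at infinity, such that $C(w_s^4g,\phi)=0$ and
\[
m(w_s^4g)=m-s^2\Big(6m-\frac5{2\pi}\int_MN|\nabla N|^2\,dv\Big)+O(s^3).
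\]
In particular, the mass decreases along this curve if
\begin{equation}\label{weak}
5\int_MN|\nabla N|^2\,dv<12\pi m .
\end{equation}
\end{prop}

The left-hand side of \eqref{weak} is quadratic in the gravitational field and the right-hand side is linear in it. Hence \eqref{weak} is a weak-field condition, and Proposition \ref{prop:nosym} is the direct continuation of Derrick's computation.

\begin{rem}
Two questions are not answered in this paper. We do not know whether a soliton which has no mirror and violates \eqref{weak} can be stable. Moreover, the growth in Theorem \ref{thm:growth} is proved for the linearized evolution only.
\end{rem}

\section{Model examples}\label{sec:examples}

Here we list some classes of solutions to which Theorems \ref{thm:growth} and \ref{thm:mass} apply. In each case the fall-off \eqref{decay} is understood.

\subsection{Axisymmetric solitons}
Static axisymmetric solutions on $M=\R^3$ are usually written in spherical coordinates $(\rho,\theta,\varphi)$ as
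\begin{equation}\label{axi}
\bg=-N^2dt^2+A\,(d\rho^2+\rho^2d\theta^2)+B\,\rho^2\sin^2\theta\,d\varphi^2,
\end{equation}
where $N,A,B$ and $\phi$ depend only on $(\rho,\theta)$. The map $\varphi\mapsto-\varphi$ is a mirror. Therefore {\it all such solitons are unstable}, whether or not they are symmetric about the equator. A typical model is a real field with $V=\frac12\mu^2\phi^2-\frac14\phi^4$.

\subsection{Complex fields with a winding number}
The solitons computed in \cite{KKRS} have a metric of the form \eqref{axi} and a complex field
\[
\phi=Z(\rho,\theta)\,e^{in\varphi},\qquad n\ne0 ,
\]
with a potential depending on $|\phi|$. Here $Y=\R^2$. The map $\varphi\mapsto-\varphi$ conjugates $\phi$, so it is not a mirror. However, the reflection $\theta\mapsto\pi-\theta$ is a mirror whenever $Z$ and the metric are even about the equatorial plane. Every soliton of this form is unstable, for every winding number and every potential.

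\subsection{Scalar--tensor theories}
Consider the Lagrangian
\[
F(\phi)R-Z(d\phi,d\phi)-2U(\phi)
\]
with $F>0$ and $F(\phi_\infty)=1$. The conformal metric $F(\phi)\bg$ solves \eqref{ES} with the potential $V=U/F^2$ and the target metric
\[
F^{-1}Z+\tfrac32F^{-2}\,dF\otimes dF .
\]
This change of frame preserves mirrors. Hence our theorems hold in every such theory in which the target metric is positive definite. This includes $f(R)$ gravity in the range where $f'>0$ and $f''\neq0$.

\section{Instability of the static solutions}\label{sec:instab}

In this section a soliton $(g,N,\phi)$ is fixed. Integrals are taken over $M$ with respect to $dv=dv_g$, unless indicated otherwise. The mirror enters only in Subsection \ref{sub:negative}.

\subsection{Linearization of the Einstein--scalar system}

A perturbation of $(g,\phi)$ is a pair $q=(h,\xi)$, where $h$ is a symmetric $2$-tensor and $\xi$ is a section of $\phi^*TY$. Such a pair $v=(k,\eta)$ can also be read as a velocity, and then we put
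\[
K_v=\frac k{2N},\qquad\Pi_v=\frac\eta N,\qquad\pi_v=K_v-(\tr K_v)\,g .
\]
We define the symmetric kinetic form $T$ and the momentum constraint operator $\M$ by
\[
T(v,w)=\int N\big(\langle\pi_v,K_w\rangle+\langle\Pi_v,\Pi_w\rangle\big),\qquad
\M v=\dv\pi_v-\langle\Pi_v,d\phi\rangle .
\]
The spaces of admissible perturbations are
\[
\Z^s=\{v\in H^s:\ \M v=0\},\qquad s=1,2,\dots,\infty .
\]
For a vector field $X$ we write $\G X=(\mathcal L_Xg,\,d\phi(X))$. By $C'$ we denote the derivative of the map \eqref{constraint} at $(g,\phi)$.

\begin{lemma}\label{lem:id}
The following identities hold for smooth $v$, $X$ and $\tau$, where $X$ has compact support in \eqref{id1}:
\begin{align}
T(v,\G X)&=-\int(\M v)(X),\label{id1}\\
N\,C'v&=-2\dv(N^2\M v),\label{id2}\\
\M\,\G(N^2\nabla\tau)&=0.\label{id3}
\end{align}
Moreover, for $v=\G(N^2\nabla\tau)$ we have
\begin{equation}\label{Ktau}
K_v=N\nabla^2\tau+dN\otimes d\tau+d\tau\otimes dN,\qquad
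\tr K_v=N^{-1}\dv(N^2\nabla\tau).
\end{equation}
\end{lemma}

\begin{proof}
We have $T(v,\G X)=\int\langle\pi_v,\nabla X\rangle+\langle\Pi_v,d\phi(X)\rangle$, and \eqref{id1} follows by an integration by parts.

For $v=(h,\xi)$, the standard formula for the variation of the scalar curvature gives
\[
C'v=-\dv(\dv h-d\tr h)+\langle\Ric-d\phi\otimes d\phi,h\rangle+2\langle d\phi,\nabla\xi\rangle+2\langle\grad V,\xi\rangle .
\]
By \eqref{s1}--\eqref{s3},
\begin{align*}
NC'v&=-N\dv(\dv h-d\tr h)+\langle\nabla^2N,h\rangle-\Delta N\tr h+2\dv\big(N\langle\xi,d\phi\rangle\big)\\
&=-\dv\Big(N(\dv h-d\tr h)-h(\nabla N,\cdot)+(\tr h)\,dN-2N\langle\xi,d\phi\rangle\Big).
\end{align*}
The $1$-form in the last bracket equals $2N^2\M v$, which proves \eqref{id2}.

Formulas \eqref{Ktau} are immediate from the definitions. Using them and the identity $\dv\nabla^2\tau=d\Delta\tau+\Ric(\nabla\tau,\cdot)$, we find
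\[
\dv K_v-d\tr K_v=\big(N\Ric-\nabla^2N+(\Delta N)\,g\big)(\nabla\tau,\cdot)=N\langle d\phi(\nabla\tau),d\phi\rangle .
\]
Since $\Pi_v=N\,d\phi(\nabla\tau)$, this is \eqref{id3}.
\end{proof}

Now we keep $N$ fixed and consider compactly supported variations of the functional
\[
(\tilde g,\tilde\phi)\longmapsto\int N\,C(\tilde g,\tilde\phi)\,dv_{\tilde g}.
\]
By \eqref{constraint} and \eqref{id2}, the pair $(g,\phi)$ is a critical point. Let $Q$ be one half of the Hessian at this point. We call $Q$ the {\it potential energy}. The usual second variation of the Einstein--Hilbert integral gives
\begin{equation}\label{Q}
\begin{split}
Q(q,q)=\int N\Big(&\tfrac14|\nabla h|^2-\tfrac12|\dv h|^2+\tfrac12\langle\dv h,d\tr h\rangle\\
&-\tfrac14|d\tr h|^2+|\nabla\xi|^2\Big)+\int\ell(q,\nabla q).
\end{split}
\end{equation}
Here $\ell$ is a sum of terms of the form $q*\nabla q$ and $q*q$ with smooth bounded coefficients. The coefficients of the terms containing $h$ are built from $\nabla N$, $\nabla^2N$, the curvature of $g$, $d\phi$, $V(\phi)$ and $\grad V(\phi)$. By \eqref{decay} and \eqref{s3}, each undifferentiated factor $h$ therefore comes with a factor $O(r^{-1})$. It follows that $Q$ is a symmetric bilinear form which is continuous in the norm
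\begin{equation}\label{norm}
\|\nabla h\|_{L^2}+\|r^{-1}h\|_{L^2}+\|\xi\|_{H^1},
\end{equation}
and in particular on $H^1$.

\begin{lemma}\label{lem:diffeo}
Let $X$ be a smooth vector field and let $w$ be smooth with compact support. Then
\begin{equation}\label{id4}
Q(\G X,w)=-\int N^2\,(\M w)\big(\nabla(N^{-1}XN)\big).
\end{equation}
\end{lemma}

\begin{proof}
Pull back $(g,N,\phi)$ by the local flow of $X$ near the support of $w$. Each pull-back solves \eqref{s1}--\eqref{s3}. Hence it is a critical point of the above functional, formed with the pulled-back lapse. Differentiating this statement with respect to the flow parameter and using $C(g,\phi)=0$, we obtain
\[
2Q(\G X,w)+\int(XN)\,C'w=0 .
\]
Now we insert \eqref{id2} and integrate by parts.
\end{proof}

Finally, we write down the linearized evolution. For a lapse $\alpha$ and zero shift, the ADM Lagrangian of \eqref{ES} is
\[
\int\alpha\big(|K|^2-(\tr K)^2+|\Pi|^2-C\big)\,dv,\qquad\partial_tg=2\alpha K,\quad\partial_t\phi=\alpha\Pi .
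\]
If $q(t)$ is the perturbation of $(g,\phi)$ and $a(t)$ is that of the lapse, the quadratic part of this Lagrangian equals $T(\dot q,\dot q)-Q(q,q)-\int a\,C'q$. Thus the linearized system with zero shift consists of the equation
\begin{equation}\label{lin}
T(\ddot q,w)+Q(q,w)+\tfrac12\int a\,C'w=0\qquad\text{for all}\quad w\in C_c^\infty
\end{equation}
and of the constraints
\begin{equation}\label{lincon}
C'q=0,\qquad\M\dot q=0 .
\end{equation}
The kinetic energy \eqref{kinetic} is $\K=T(\dot q,\dot q)$.

\subsection{Existence of solutions}

We recall the following standard fact.

\begin{lemma}\label{lem:exist}
Let $q_0,q_1\in H^\infty$ satisfy $C'q_0=0$ and $\M q_1=0$. Then problem \eqref{lin}--\eqref{lincon} has a solution $(q,a)\in C^\infty(\R;H^\infty)$ with $q(0)=q_0$ and $\dot q(0)=q_1$.
\end{lemma}

\begin{proof}
We use the wave gauge relative to the static metric, see \cite[Ch.~VI]{CB}. In this gauge the linearization of \eqref{ES} is a system of linear wave equations. Its coefficients do not depend on $t$ and are bounded together with all their derivatives. By the energy estimates, data in $H^\infty$ give a solution in $C^\infty(\R;H^\infty)$.

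We take the perturbations of the lapse and the shift to be zero at $t=0$, and we choose their time derivatives so that the gauge condition holds at $t=0$. By the constraints, its time derivative also vanishes there. The Bianchi identity gives a homogeneous wave equation for the gauge condition, so that it holds for all $t$.

Let $\beta(t)$ be the perturbation of the shift in this solution. The gauge transformation generated by the spatial vector field $-\int_0^t\beta(t')\,dt'$ removes $\beta$. It preserves the regularity and the Cauchy data.
\end{proof}

\subsection{Correction of the constraint}

The next lemma turns approximate solutions of the momentum constraint into exact ones.

\begin{lemma}\label{lem:P}
There is a linear map $P$, bounded from $H^s$ to $\Z^s$ for every integer $s\ge1$, such that
\begin{equation}\label{Pest}
\|Pv-v\|_{H^1}\le C\,\|r\,\M v\|_{L^2}.
\end{equation}
In particular, $\Z^\infty$ is dense in $\Z^1$.
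\end{lemma}

\begin{proof}
Let $D$ be the completion of the compactly supported vector fields in the norm $\|\nabla X\|_{L^2}$. On $D$ we have the Hardy inequality $\|r^{-1}X\|_{L^2}\le C\|\nabla X\|_{L^2}$. Put $SX=\frac12\mathcal L_Xg$. We first show that
\begin{equation}\label{Korn}
\|\nabla X\|_{L^2}\le C\|SX\|_{L^2}\qquad\text{for}\quad X\in D .
\end{equation}
An integration by parts gives
\[
2\|SX\|_{L^2}^2=\|\nabla X\|_{L^2}^2+\|\dv X\|_{L^2}^2-\int\Ric(X,X).
\]
Since $\Ric=O(r^{-3})$, the last term is weakly continuous on $D$. If \eqref{Korn} failed, a normalized sequence with $SX_j\to0$ would have a weak limit $X\in D$ with $SX=0$ and $\int\Ric(X,X)\ge1$. This would be a non-zero Killing field tending to zero at infinity. There is no such field on an asymptotically flat manifold \cite{CO}, and \eqref{Korn} follows.

Let $v\in H^s$. Since $d\phi=O(r^{-1})$, the Hardy inequality shows that $\M v$ is a bounded functional on $D$. Its norm is at most $C\|v\|_{L^2}$, and also at most $C\|r\M v\|_{L^2}$. By \eqref{Korn} and the Lax--Milgram lemma, there is a unique $X\in D$ with
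\[
\dv SX=\M v,
\]
and $\|\nabla X\|_{L^2}$ obeys both of these bounds. The operator $\dv S$ is elliptic. In the end, we apply its interior estimates on unit balls to $X$ minus its mean value, and we control the terms of order zero by the Hardy inequality. Summing over a covering of $M$ gives
\[
\|\nabla X\|_{H^s}\le C_s\big(\|\M v\|_{H^{s-1}}+\|\nabla X\|_{L^2}\big).
\]

Let $v_X$ be the pair with $K_{v_X}=SX-\frac12(\tr SX)g$ and $\Pi_{v_X}=0$. Then $\pi_{v_X}=SX$, so that $\M v_X=\M v$. The map $Pv=v-v_X$ has the stated properties. To obtain the density, we approximate $v\in\Z^1$ in $H^1$ by smooth compactly supported pairs and apply $P$.
\end{proof}

\subsection{Perturbations of negative energy}\label{sub:negative}

From now on the soliton has a mirror. The surface $\Sigma$ is totally geodesic. If $\nu$ is its unit normal pointing into $M_+$, then $\partial_\nu N=0$ and $d\phi(\nu)=0$ on $\Sigma$. We denote by
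\begin{equation}\label{B}
B=\Big(\big(2\nabla^2N+N\,d\phi\otimes d\phi\big)\big|_{T\Sigma}\Big)^{\circ}
\end{equation}
the trace-free part of the indicated tensor on $\Sigma$.

The first step is to translate one half of the soliton.

\begin{lemma}\label{lem:half}
There is $v_0=(h_0,\xi_0)\in\Z^1$ with the following properties:
\begin{enumerate}
\item $v_0$ is smooth on $\overline M_+$ and vanishes on $\Sigma\cup M_-$;
\item $Q(v_0,v_0)=0$;
\item the one-sided derivative of $h_0$ on $\Sigma$ satisfies $\big((\nabla_\nu h_0)|_{T\Sigma}\big)^\circ=-2B$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\it Step 1: the translation.} We choose a smooth function $\tau$ on $M$ such that
\begin{equation}\label{tau}
\tau\circ\sigma=-\tau,\qquad N\partial_\nu\tau=1\ \text{ on }\Sigma,\qquad\tau=x_3+O_\infty(1).
\end{equation}
For large $r$ we take $\tau=x_3/(N|\nabla x_3|)$, where we may assume that $x_3>0$ in $M_+$. Near a compact part of $\Sigma$ we take the signed distance to $\Sigma$ divided by $N$, and elsewhere we take zero. These functions are odd and satisfy the second condition in \eqref{tau}. Both properties survive when they are glued by a $\sigma$-invariant partition of unity.

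Put $X=N^2\nabla\tau$ and $v=\G X$. Then $X=\partial_3+O_\infty(r^{-1})$. Hence
\[
\mathcal L_Xg=O_\infty(r^{-2}),\qquad d\phi(X)=O_\infty(r^{-3/2-\ve}),\qquad XN=O_\infty(r^{-2}).
\]
In particular $v\in H^\infty$, and $v\in\Z^\infty$ by \eqref{id3}.

{\it Step 2: $v$ vanishes on $\Sigma$.} There we have $X=N\nu$, so $d\phi(X)=0$. Since $\sigma^*K_v=-K_v$, the tangential components of $K_v$ and the component $K_v(\nu,\nu)$ vanish on $\Sigma$. Let $e$ be tangent to $\Sigma$. As $\Sigma$ is totally geodesic, $\nabla^2\tau(e,\nu)=\partial_e(\partial_\nu\tau)$. By \eqref{Ktau} and \eqref{tau},
\[
K_v(e,\nu)=N\partial_e(\partial_\nu\tau)+(\partial_eN)\,\partial_\nu\tau=\partial_e(N\partial_\nu\tau)=0 .
\]
We define $v_0=v$ on $M_+$ and $v_0=0$ elsewhere. Because $v$ vanishes on $\Sigma$, we have $v_0\in H^1$ and $\M v_0=0$. This proves (1).

{\it Step 3: the energy.} For $w\in C_c^\infty(M_+)$ we have $Q(v_0,w)=Q(\G X,w)$, and this number is given by \eqref{id4}. Both sides of \eqref{id4} are continuous in $w\in H^1$, because $\nabla(N^{-1}XN)\in L^2$. Moreover, $v_0$ belongs to the closure of $C_c^\infty(M_+)$ in $H^1$. Thus we may take $w=v_0$, and (2) follows from $\M v_0=0$.

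{\it Step 4: the corner.} Let $\mathcal R(e,e')=\langle\mathrm{Rm}(e,\nu)\nu,e'\rangle$ for $e,e'\in T\Sigma$, with the sign which makes $\mathcal R$ positive on a round sphere. On $\Sigma$ we have $\nabla\tau=N^{-1}\nu$. Commuting covariant derivatives, we obtain
\[
(\nabla_\nu\nabla^2\tau)|_{T\Sigma}=\nabla^2_\Sigma(N^{-1})-N^{-1}\mathcal R,\qquad
\nabla^2\tau(\nu,e)=-N^{-2}\partial_eN .
\]
We differentiate \eqref{Ktau}. Since $\partial_\nu N=0$ and $d\tau|_{T\Sigma}=0$, we get
\[
(\nabla_\nu K_v)|_{T\Sigma}=N\nabla_\Sigma^2(N^{-1})-\mathcal R-2N^{-2}dN\otimes dN=-N^{-1}\nabla^2_\Sigma N-\mathcal R .
\]
In three dimensions, $\Ric|_{T\Sigma}-\mathcal R$ is a multiple of the metric of $\Sigma$. Also, $\nabla_\Sigma^2N=\nabla^2N|_{T\Sigma}$. By \eqref{s1}, the trace-free part of the last display is therefore $-N^{-1}B$. Since $h_0=2NK_v$ on $\overline M_+$ and $\partial_\nu N=0$, this gives (3).
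\end{proof}

The second step is to round off the corner of $v_0$.

\begin{theorem}\label{thm:negative}
If a soliton has a mirror, then there is $q_0\in\Z^\infty$ such that $Q(q_0,q_0)<0$.
\end{theorem}

\begin{proof}
Let $e_r$ and $e_\perp$ be the radial and the angular unit vectors of $\Sigma$ in the end. By \eqref{decay} and \eqref{B},
\[
B(e_r,e_r)-B(e_\perp,e_\perp)=-6m\,r^{-3}+O(r^{-3-\ve}).
\]
Proposition \ref{prop:m}, whose proof in Section \ref{sec:mass} uses only Lemma \ref{lem:id}, shows that $B\not\equiv0$. We choose $\psi\in C_c^\infty(\Sigma)$ with $\psi\ge0$ and $\psi B\not\equiv0$.

Let $z$ be the signed distance to $\Sigma$ near the support of $\psi$. We extend $b=\psi B$ by parallel transport along the normal geodesics. Then
\begin{equation}\label{b}
\tr b=0,\qquad b(\nabla z,\cdot)=0 .
\end{equation}
Fix $\chi\in C_c^\infty(-1,1)$ with $\chi(0)=1$ and put, for small $\delta>0$,
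\[
w_\delta=\big(\chi(z/\delta)\,b,\ 0\big).
\]
By \eqref{b}, no derivative falls on $\chi$ in the constraint:
\[
\M w_\delta=\chi(z/\delta)\,\dv\big(b/(2N)\big).
\]
This $1$-form is bounded uniformly in $\delta$. Its support lies in a fixed compact set and has volume $O(\delta)$. Hence \eqref{Pest} gives
\begin{equation}\label{Pw}
\|Pw_\delta-w_\delta\|_{H^1}=O(\delta^{1/2}).
\end{equation}

Next we evaluate $Q(v_0,w_\delta)$ from \eqref{Q}. On the support of $w_\delta$ we have $v_0=O(\delta)$ and $\nabla v_0=O(1)$. The tensor $k_\delta=\chi(z/\delta)b$ satisfies
\[
\nabla k_\delta=\delta^{-1}\chi'(z/\delta)\,dz\otimes b+O(1),\qquad\dv k_\delta=O(1),\qquad\tr k_\delta=0 .
\]
Thus all terms coming from \eqref{Q}, except the first one, have bounded integrands and contribute $O(\delta)$. The first term gives
\begin{align*}
Q(v_0,w_\delta)&=\frac14\int_{\{0<z<\delta\}}N\,\delta^{-1}\chi'(z/\delta)\,\langle\nabla_{\nabla z}h_0,b\rangle+O(\delta)\\
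&=-\frac14\int_\Sigma N\langle\nabla_\nu h_0,b\rangle\,dA+O(\delta)
=\frac12\int_\Sigma N\psi|B|^2\,dA+O(\delta),
\end{align*}
where we used Lemma \ref{lem:half}(3). In view of \eqref{Pw}, we can fix $\delta$ so small that $w=Pw_\delta\in\Z^\infty$ satisfies $Q(v_0,w)>0$. By Lemma \ref{lem:half}(2),
\[
Q(v_0-sw,v_0-sw)=-2s\,Q(v_0,w)+s^2Q(w,w)<0
\]
for small $s>0$. Since $Q$ is continuous on $H^1$ and $\Z^\infty$ is dense in $\Z^1$, the theorem follows.
\end{proof}

\subsection{Sign of the kinetic energy}

The integrand of $T$ is indefinite. On solutions of the momentum constraint, however, its negative part can be removed by a change of the time slicing, {\it cf.} \cite{PW}.

\begin{lemma}\label{lem:T}
Let $v\in\Z^\infty$. Then $T(v,v)\ge0$. Moreover, $T(v,v)$ does not change if $\G(N^2\nabla\tau)$ with $\tau\in H^\infty$ is added to $v$.
\end{lemma}

\begin{proof}
By density, \eqref{id1} holds for $v,X\in H^\infty$. By \eqref{id3}, the pair $\G(N^2\nabla\tau)$ belongs to $\Z^\infty$, and by \eqref{id1} it is $T$-orthogonal to all of $\Z^\infty$. This proves the second assertion.

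The functions $N^{-1}\dv(N^2\nabla\tau)$ with $\tau\in C_c^\infty$ are dense in $L^2(N\,dv)$. Indeed, a function $u\in L^2$ orthogonal to all of them solves $\dv(N^2\nabla u)=0$. For a cut-off function $\zeta$ we then have
\[
\int N^2\zeta^2|\nabla u|^2\le4\int N^2u^2|\nabla\zeta|^2 .
\]
Letting $\zeta\to1$ with $\sup|\nabla\zeta|\to0$, we see that $u$ is constant, and so $u=0$.

By \eqref{Ktau}, we can therefore choose $\tau_j\in C_c^\infty$ such that $v_j=v-\G(N^2\nabla\tau_j)$ satisfies $\tr K_{v_j}\to0$ in $L^2$. Then
\[
T(v,v)=T(v_j,v_j)\ge-\int N(\tr K_{v_j})^2\longrightarrow0 .\qedhere
\]
\end{proof}

\subsection{Proof of exponential instability}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Let $q_0$ be given by Theorem \ref{thm:negative}. By \eqref{id2}, the operator $C'$ vanishes on $\Z^\infty$. Thus Lemma \ref{lem:exist} provides a solution with $q(0)=q_0$ and $\dot q(0)=0$.

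By \eqref{lincon} we have $\dot q(t)\in\Z^\infty$. Since $q_0\in\Z^\infty$, we also have $q(t)\in\Z^\infty$ for all $t$. Equation \eqref{lin} extends to $w\in H^\infty$, and for $w\in\Z^\infty$ the term with the lapse drops out:
\begin{equation}\label{reduced}
T(\ddot q,w)+Q(q,w)=0\qquad\text{for all}\quad w\in\Z^\infty .
\end{equation}
Taking $w=\dot q$, we see that
\[
E:=T(\dot q,\dot q)+Q(q,q)=Q(q_0,q_0)<0
\]
is conserved. Let $I(t)=T(q,q)$. Taking $w=q$ in \eqref{reduced}, we obtain
\[
I'=2T(q,\dot q),\qquad I''=2T(\dot q,\dot q)-2Q(q,q)=4\K-2E .
\]
By Lemma \ref{lem:T} we have $I\ge0$ and $I''\ge-2E>0$. As $I'(0)=0$, both $I$ and $I'$ are positive for $t>0$.

The form $T$ is non-negative on $\Z^\infty$, so the Cauchy--Schwarz inequality gives
\[
(I')^2\le4\,I\,\K\le I\,I'' .
\]
Hence $I'/I$ is non-decreasing for $t>0$. With $\lambda=I'(1)/I(1)>0$, we conclude that
\[
\K(t)\ge\frac{I'(t)^2}{4I(t)}\ge\frac{\lambda^2}4\,I(t)\ge\frac{\lambda^2}4\,I(1)\,e^{\lambda(t-1)}\qquad\text{for}\quad t\ge1 .
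\]

It remains to consider a gauge transformation generated by $\tau\partial_t+W$, with $W$ tangent to $M$. It adds $\G W$ to $q$ and $\dot W-N^2\nabla\tau$ to the shift $\beta$. The pair $(2NK,N\Pi)=\dot q-\G\beta$ therefore changes by $\G(N^2\nabla\tau)$. By Lemma \ref{lem:T}, this does not affect $\K$.
\end{proof}

\section{The mass of a soliton}\label{sec:mass}

We use one fact from the theory of elliptic operators on asymptotically flat manifolds. Let $C^{k,\alpha}_{-\gamma}$ be the weighted H\"older space of functions decaying like $r^{-\gamma}$. For $0<\gamma<1$ and $k\ge0$, the Laplacian is an isomorphism from $C^{k+2,\alpha}_{-\gamma}$ onto $C^{k,\alpha}_{-\gamma-2}$, see \cite[Sec.~9]{LP}. The same is true for $\dv(N^2\nabla\,\cdot\,)$, because $N^{-2}\dv(N^2\nabla\,\cdot\,)$ is a compact perturbation of $\Delta$ and is injective by the maximum principle. It is then also true for $\Delta+V(\phi)$, since \eqref{s2} gives
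\begin{equation}\label{conj}
\big(\Delta+V(\phi)\big)(Nu)=N^{-1}\dv(N^2\nabla u).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:m}]
Suppose that $m=0$. Then $\dv(N^2\nabla x_i)=O_\infty(r^{-2-\ve})$. Hence, for $i=1,2,3$, there is a function $\tau_i=x_i+O_\infty(r^{-\ve})$ on $M$ with $\dv(N^2\nabla\tau_i)=0$. Put $X_i=N^2\nabla\tau_i$ and $v=\G X_i$. By Lemma \ref{lem:id}, we have $\tr K_v=0$ and $\dv K_v=\langle\Pi_v,d\phi\rangle$. Therefore
\[
\dv\big(K_v(X_i,\cdot)\big)=\langle K_v,\nabla X_i\rangle+\langle\Pi_v,d\phi(X_i)\rangle=N\big(|K_v|^2+|\Pi_v|^2\big).
\]
Since $K_v=O(r^{-2-\ve})$ and $X_i=O(1)$, the flux through large spheres tends to zero. Thus $v=0$, that is, $X_i$ is a Killing field and $d\phi(X_i)=0$.

Consider $X=\sum_ic_iX_i$ with $c\in\R^3\setminus\{0\}$. This field tends to the constant vector $c$ at infinity, so it has an unbounded orbit. It cannot vanish at a point $p$, because its flow would then preserve the distance from $p$. Hence $X_1,X_2,X_3$ span every tangent space, and $\phi$ is constant. This contradicts Definition \ref{def:soliton}.
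\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mass}]
Let $q_0$ be as in Theorem \ref{thm:negative}, and let $q_j\in C_c^\infty$ converge to $q_0$ in $H^1$. Then $\M q_j\to0$ in $L^2$. Let $u_j$ be the decaying solution of
\[
4\dv(N^2\nabla u_j)=\dv(N^2\M q_j).
\]
We have $\|\nabla u_j\|_{L^2}\le C\|\M q_j\|_{L^2}\to0$. From \eqref{constraint} we get $C'(4yg,0)=8(\Delta+V(\phi))y$ for every function $y$. Together with \eqref{id2} and \eqref{conj}, this shows that
\[
\tilde q_j=q_j+(4Nu_j\,g,\ 0)
\]
satisfies $C'\tilde q_j=0$. By the Hardy inequality, $\tilde q_j\to q_0$ in the norm \eqref{norm}. We fix $j$ such that $Q(\tilde q_j,\tilde q_j)<0$, and we write $q_j=(h,\xi)$.

Put $\hat g_s=g+sh$ and $\phi_s=\exp_\phi(s\xi)$. The equation $C(w^4\hat g_s,\phi_s)=0$ reads
\begin{equation}\label{Lich}
-8\Delta_{\hat g_s}w+\big(R(\hat g_s)-|d\phi_s|^2_{\hat g_s}\big)\,w=2V(\phi_s)\,w^5 .
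\end{equation}
Its linearization in $w$ at $(s,w)=(0,1)$ is $-8(\Delta+V(\phi))$. Fix $\gamma\in(1/2,1)$. The implicit function theorem gives a smooth curve of solutions $w_s\in1+C^{2,\alpha}_{-\gamma}$, and by uniqueness $\partial_sw_s|_{s=0}=Nu_j$. So $g_s=w_s^4\hat g_s$ and $\phi_s$ form a curve of solutions of \eqref{constraint} with the tangent vector $\tilde q_j$.

We now use the functional of Regge and Teitelboim \cite{RT},
\[
\mathcal H(\tilde g,\tilde\phi)=16\pi\,m(\tilde g)+\int N\,C(\tilde g,\tilde\phi)\,dv_{\tilde g},
\]
where $\tilde\phi=\phi$ outside a fixed compact set. The mass cancels the part of the scalar curvature which is a divergence. For this reason $\mathcal H$ extends to a smooth function of $\tilde g-g\in C^{2,\alpha}_{-\gamma'}$ and of $\tilde\phi$, for every $\gamma'>1/2$; see also \cite{Bartnik}.

In compactly supported directions, the first derivative of $\mathcal H$ at $(g,\phi)$ is zero and the second derivative is $2Q$. If $1/2<\gamma'<\gamma$, tensors in $C^{2,\alpha}_{-\gamma}$ are limits of compactly supported ones in $C^{2,\alpha}_{-\gamma'}$, and hence also in the norm \eqref{norm}. Thus both statements extend to our directions. Since $C(g_s,\phi_s)=0$, we obtain
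\[
16\pi\,m(g_s)=\mathcal H(g_s,\phi_s)=16\pi m+s^2Q(\tilde q_j,\tilde q_j)+O(s^3).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nosym}]
We write $V=V(\phi)$ and $w=1+y$. For the fixed pair $(g,\phi)$, equation \eqref{Lich} becomes $\Delta w=\frac14V(w-w^5)$, that is,
\begin{equation}\label{y}
(\Delta+V)\,y=-V\big(\tfrac52y^2+O(y^3)\big).
\end{equation}
The implicit function theorem gives a smooth curve of solutions $y_s\in s+C^{2,\alpha}_{-\gamma}$ with $y_0=0$. By \eqref{s2} and uniqueness, $y_s=sN+O(s^2)$ uniformly on $M$. Since $V=O_\infty(r^{-3-\ve})$, we have $y_s=s+A_s/r+o(1/r)$, and this expansion may be differentiated once.

We multiply \eqref{y} by $N$ and integrate over $M$. Green's formula gives
\[
-4\pi A_s-4\pi ms=-\frac52s^2\int VN^3+O(s^3).
\]
In the rescaled coordinates $(1+s)^2x$, the metric $w_s^4g$ is asymptotically flat with the mass $(1+s)^2m+2(1+s)A_s$. Therefore
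\[
m(w_s^4g)=m+s^2\Big(-m+\frac5{4\pi}\int VN^3\Big)+O(s^3).
\]
Finally, by \eqref{s2},
\[
\int VN^3=-\int N^2\Delta N=-4\pi m+2\int N|\nabla N|^2 ,
\]
and the stated expansion follows.
\end{proof}

\end{document}
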